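\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Hom}{\on{Hom}}
\nc{\RHom}{\on{RHom}}
\nc{\Ext}{\on{Ext}}
\nc{\Rep}{\on{Rep}}
\nc{\id}{\on{id}}
\nc{\ind}{\mathbf{ind}}
\nc{\one}{\mathbf{1}}
\nc{\BC}{\mathbb{C}}
\nc{\BQ}{\mathbb{Q}}
\nc{\BZ}{\mathbb{Z}}
\nc{\BM}{\mathbb{M}}
\nc{\BW}{\mathbb{W}}
\nc{\CO}{\mathcal{O}}
\nc{\CY}{\mathcal{Y}}
\nc{\fg}{\mathfrak{g}}
\nc{\ft}{\mathfrak{t}}
\nc{\fm}{\mathfrak{m}}
\nc{\fp}{\mathfrak{p}}
\nc{\cL}{\check\Lambda}
\nc{\gmod}{\widehat{\mathfrak g}\text{-}\mathrm{mod}}
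\nc{\KL}{\mathsf{KL}}
\nc{\sO}{\mathsf{O}}
\nc{\sQ}{\mathsf{Q}}
\nc{\sB}{\mathsf{B}}
\nc{\sM}{\mathsf{M}}
\nc{\sF}{\mathsf{F}}
\nc{\sG}{\mathsf{G}}
\nc{\sI}{\mathsf{I}}
\nc{\sft}{\mathsf{t}}
\nc{\sfs}{\mathsf{s}}

\title[The Kazhdan--Lusztig equivalence at every negative level]{The Kazhdan--Lusztig equivalence and its Iwahori extension at every negative level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gaitsgory conjectured that the Kazhdan--Lusztig equivalence extends to an equivalence between Iwahori-integrable Kac--Moody modules at a negative level and modules over the mixed quantum group. Chen and Fu constructed an equivalence between these two categories away from small roots of unity, and left open whether it extends the Kazhdan--Lusztig functor. We prove the conjecture, with its three compatibilities, for every reductive group and every negative rational level. On the way we prove that the original braided monoidal equivalence holds at every such level, in all types. The main new input is a positivity property of the Knizhnik--Zamolodchikov equation.
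\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\ssec{What is proved here?}

\sssec{}
Let $G$ be a connected reductive group over $\BC$, with coweight lattice $\Lambda$ and weight lattice $\cL$. Let $\kappa$ be \emph{any} positive definite $W$-invariant $\BQ$-valued form on $\Lambda$, and let $(\,,)$ be the dual form on $\cL$. We consider Kac--Moody modules at the level $-\kappa$, measured from the critical level. The quantum parameter is given by $q^{(\lambda,\mu)}=\exp(\pi i(\lambda,\mu))$.

\begin{mainthm} \label{t:A}
There is a braided monoidal equivalence $\sF$ from the category of finitely generated $G(\CO)$-integrable Kac--Moody modules at the level $-\kappa$ to the category of finite-dimensional $\cL$-graded modules over Lusztig's quantum group. It sends each Weyl module to the Weyl module with the same highest weight. In particular, the former category is rigid.
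\end{mainthm}

\sssec{}
Following \cite{Ga}, let $\gmod^I_{-\kappa}$ be the DG category of Iwahori-integrable modules, and let $\Rep^{\on{mxd}}_q(G)$ be the DG category of modules over the mixed quantum group. The first contains the Wakimoto modules $\BW^\lambda$, and the second contains the Verma modules $\BM_q^\lambda$. Put
$$\Lambda^\sharp=\{\nu\in\cL\mid(\nu,\cL)\subset\BZ\};$$
for integral $\kappa$ this is $\kappa(\Lambda)\simeq\Lambda$. An element $\nu\in\Lambda^\sharp$ acts on $\gmod^I_{-\kappa}$ by convolution with the Wakimoto sheaf $J_\nu$. It acts on $\Rep_q^{\on{mxd}}(G)$ by tensoring with the one-dimensional module $k^\nu$.

Our main result is Conjecture 9.2.2 of \cite{Ga}, with no condition on the order of $q$.

\begin{mainthm} \label{t:B}
There is an equivalence of DG categories
$$\sF^I:\gmod^I_{-\kappa}\simeq\Rep^{\on{mxd}}_q(G)$$
such that:

\smallskip
\noindent{\em(i)} the restriction of $\sF^I$ to $\gmod^{G(\CO)}_{-\kappa}$ is isomorphic to $\sF$ followed by the forgetful functor from Lusztig's quantum group to the mixed one;

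\smallskip
\noindent{\em(ii)} $\sF^I(J_\nu\star-)\simeq k^\nu\otimes\sF^I(-)$ for every $\nu\in\Lambda^\sharp$;

\smallskip
\noindent{\em(iii)} $\sF^I(\BW^\lambda)\simeq\BM^\lambda_q$ for every $\lambda\in\cL$.
\end{mainthm}

Our $\sF$ is defined by the formula of Kazhdan and Lusztig. Moreover, the proof of Theorem \ref{t:B} works for any equivalence as in Theorem \ref{t:A} that extends to a formal neighborhood of $\kappa$. The equivalence of \cite{KL} is of this kind, since it is obtained by specializing a family.

\ssec{What was known before?}

Suppose that $G$ is simple and that $\kappa$ is $p/p'$ times the basic form, with $p,p'$ coprime.

\sssec{}
The closest earlier result is due to Chen and Fu \cite{CF}, who use factorization algebras to construct an equivalence between the two categories in Theorem \ref{t:B}. They need $p$ to exceed the lacing number, and to be at least $h-1$ or $h^\vee-1$, depending on $p'$. For example, they need $p\geq n$ in type $A_n$ and $p\geq29$ in type $E_8$. Property (i) is stated in \cite[Sect. 1.1]{CF} as an expectation.

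For $q$ of odd order, Losev \cite{Lo} and Situ \cite{Si} relate blocks of the mixed category to the affine Hecke category. The consequence of (i) and (iii) that concerns derived Weyl modules was proved in \cite{Ga} itself.

\sssec{}
Kazhdan and Lusztig \cite{KL} proved Theorem \ref{t:A} for simply-laced $G$. As tabulated in \cite{CF}, they require $p\geq3,14,20,32$ in types $D_{2n+1},E_6,E_7,E_8$, respectively. Etingof and Penneys \cite{EP} gave another approach to the rigidity step. For the remaining types, the equivalence is stated in \cite[8.4]{Lu2} for $p$ above an unspecified bound. Liu and Wang \cite{LW} have announced a proof in these types at the levels opposite to admissible ones, that is, for $p\geq h^\vee$ or $p\geq h$.

\ssec{How does the proof go?}

\sssec{}
We deform the level. At the generic point, Theorem \ref{t:A} is the theorem of Drinfeld and Kazhdan--Lusztig, so the problem is to match lattices. We show that this reduces to the non-vanishing of one family of connection coefficients of the Knizhnik--Zamolodchikov (KZ) equation. At a negative level the relevant equation preserves the cone of positive definite operators, and so these coefficients are positive. Rigidity is not needed as an input.

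For Theorem \ref{t:B} we use fusion to view the affine category $\CO$ as a module category over representations of the quantum group. The Verma modules then produce a functor to representations of the quantum Borel. The monodromy of fusion supplies the other half of the mixed quantum group. We compute this functor on antidominant dual Verma modules, and reach all Wakimoto modules by means of the functors $J_\nu$.

\sssec{}
Several ingredients are borrowed. The pro-object that defines $\sF$ is that of \cite{KL}; see also \cite{NT}. Sect.~\ref{ss:I} is an instance of the Drinfeld--Pl\"ucker formalism of \cite{AB,Ga}. That monodromy in a braided module category encodes an action of a quantum function algebra is familiar from \cite{BBJ}. Checking a statement in codimension one on a deformation is the method of \cite{AJS,Fi}, which is applied to the mixed quantum group in \cite{Lo}.

\ssec{What is left open?}

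We do not treat the further compatibility with the Arkhipov--Bezrukavnikov action proposed in \cite[Sect. 11.2]{Ga}. In (ii) we construct an isomorphism of functors for each $\nu$, and do not discuss coherence in $\nu$. We do not compare $\sF^I$ with the functor of \cite{CF}.

\ssec{Plan}

Part I (Sects.~\ref{s:fusion}--\ref{s:A}) recalls the fusion product, proves the positivity statement, and deduces Theorem \ref{t:A}. Part II (Sects.~\ref{s:functor}--\ref{s:B}) constructs $\sF^I$ and proves Theorem \ref{t:B}.

\ssec{Conventions}

\sssec{}
We write $\leq$ for the dominance order and put $\bar\lambda=-w_0(\lambda)$. The notation $\mu\gg0$ means that $\mu$ is deep enough in the dominant chamber. We let $V^\lambda$ be the irreducible $G$-module with highest weight $\lambda$.

Put $A=\BC[\![\hbar]\!]$ and $S=\BC[\![\hbar,y]\!]$, and let $\fm$ denote the maximal ideal of either ring. Over these rings the level is $-\kappa/(1+\hbar)$, and $q^a$ means $\exp(\pi i(1+\hbar)a)$. A subscript on a category indicates the base ring; it is omitted for $\BC$.

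\sssec{}
For $R=\BC$ or $A$, let $\sQ_R$ be the category of $\cL$-graded modules over Lusztig's quantum group that are finite over $R$. For every $q$, we let $U^\pm$ be Lusztig's divided power algebras \cite{Lu1}. The coproduct is
$$E_i\mapsto E_i\otimes1+K_i\otimes E_i,\qquad F_i\mapsto F_i\otimes K_i^{-1}+1\otimes F_i.$$
On vectors of weights $|v|$ and $|v'|$ the braiding has the form
\begin{equation} \label{e:braiding}
c(v\otimes v')\in q^{(|v|,|v'|)}\,v'\otimes v+\sum_{\beta>0}U^+_\beta v'\otimes U^-_{-\beta}v.
\end{equation}
Associativity constraints are suppressed. We will use the standard fact that a lax module functor over a rigid monoidal category is a module functor.

\bigskip
\centerline{\bf Part I: The spherical case}

\section{Fusion: recollections} \label{s:fusion}

This section contains no new results. It records the part of the theory that holds at every negative level.

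\ssec{Highest weight structures} \label{ss:hw}

\sssec{}
For $R=\BC$ or $A$, let $\KL_R$ be the abelian category of finitely generated $G(\CO)$-integrable Kac--Moody modules over $R$. Its standard and costandard objects are the Weyl modules $\Delta_\lambda$ and the dual Weyl modules $\nabla_\lambda=D\Delta_{\bar\lambda}$. Here $D$ is the contragredient duality on $R$-flat objects.

For $R=\BC$ or $S$, let $\sO_R$ be the category of finitely generated $\cL$-graded Kac--Moody modules that are integrable for the pro-unipotent radical of $I$, with $\ft$ acting in degree $\lambda$ by $\lambda+y\rho$. Its standard and costandard objects are the Verma modules $\BM^\lambda$ and the dual Verma modules $\BM^{\vee,\lambda}$. Replacing $\cL$ by a coset $\xi\subset\cL\otimes\BQ$ gives a category $\sO^\xi$ with the same properties.

The Sugawara operator $L_0$ acts on the top of $\Delta_\lambda$ by $-(1+\hbar)(\lambda,\lambda+2\rho)/2$. Hence the natural automorphism $\theta=\exp(-2\pi iL_0)$ acts on $\Delta_\lambda$ by $q^{(\lambda,\lambda+2\rho)}$. The same formula holds for $\BM^\lambda$, with $\lambda+y\rho$ in place of $\lambda$.

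\sssec{}
In either category, consider the modules whose simple subquotients have highest weights with $|\lambda+\rho|$ below a given bound. They form a highest weight category over $R$ in the sense of \cite{Ro}, with a finite poset whose order refines the comparison of $|\lambda+\rho|$; see \cite{KL,Fi}. In $\KL_R$, distinct weights with equal $|\lambda+\rho|$ are incomparable. We call these subcategories \emph{truncations}.

We use the usual consequences. Every object is a quotient of a standardly filtered one. The kernel of a surjection between standardly filtered objects is standardly filtered. In a standard filtration, the factors with larger $|\lambda+\rho|$ can be placed first, as submodules; in a costandard filtration the order is reversed. From a standardly filtered object to a costandardly filtered one, $\Ext^{>0}$ vanishes, and $\Hom$ is free over $R$ and commutes with reduction modulo $\fm$.

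The DG categories $\gmod^{G(\CO)}_{-\kappa}$ and $\gmod^I_{-\kappa}$ are the ind-completions of $D^b(\KL)$ and $D^b(\sO)$.

\ssec{The fusion product}

\begin{prop} \label{p:fusion}
There are right exact bifunctors $\otimes$ that make $\KL_A$ a braided monoidal category, with unit $\one=\Delta_0=\nabla_0$ and twist $\theta$, and make $\sO_S$ a module category over it. Modulo $\fm$, the inclusion $\KL\subset\sO$ is a module functor. Moreover:

\smallskip
\noindent{\em(a)} Fusion preserves standardly filtered objects and short exact sequences of them. The standard multiplicities in $\Delta_\lambda\otimes\Delta_\mu$ and $\Delta_\lambda\otimes\BM^\mu$ are the same as for the finite-dimensional Lie algebra $\fg$.

\smallskip
\noindent{\em(b)} For flat $X,Y\in\KL_A$ we have $\Hom(X\otimes Y,\one)\simeq\Hom(X,DY)\simeq\Hom(Y,DX)$.

\smallskip
\noindent{\em(c)} The \emph{monodromy} $m_{X,M}:=\theta_{X\otimes M}\circ(\theta_X\otimes\theta_M)^{-1}$ satisfies
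$$m_{X,Y\otimes M}=(c_{Y,X}\otimes1)(1\otimes m_{X,M})(c_{X,Y}\otimes1).$$

\noindent{\em(d)} After inverting $\hbar$, the category $\KL_A$ becomes Drinfeld's category, that is, representations of $G$ over $\BC(\!(\hbar)\!)$ with the associator and braiding given by the KZ equation.
\end{prop}

This is due to Kazhdan and Lusztig \cite{KL}. See \cite{Zh} for the formulation by intertwining operators, and \cite{Ya,VV,RSVV} for the module category and its deformation. Several of these sources restrict the type of $\fg$, so we recall the construction, in which the type plays no role.

\sssec{Conformal blocks}
Place $X_1,\dots,X_n$ at distinct points $z_i\in\BC^\times$, a module $M$ at $0$, and the graded dual $N'$ of a flat module $N$ at $\infty$. Let $\fg_{\on{out}}$ be the Lie algebra of $\fg$-valued regular functions on the complement of these points. A \emph{block} is a linear form on the $\fg_{\on{out}}$-coinvariants of the ordinary tensor product of the modules.

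If all the modules are standard, this tensor product is induced from $\fg$ in the case of $\KL$, and from $\ft$ in the case of $\sO$. It is therefore projective relative to this subalgebra. So on standardly filtered modules the coinvariants are exact in each variable and free of finite rank, with the same ranks as for $\fg$.

As the $z_i$ vary, blocks form a vector bundle with a flat connection. It is an iterated extension of KZ connections
\begin{equation} \label{e:KZ}
\partial_i\Psi=-(1+\hbar)\sum_{j\neq i}\frac{\Omega_{ij}}{z_i-z_j}\Psi,
\end{equation}
where $j$ runs over the finite marked points and $\Omega$ is the Casimir tensor for $\kappa$. In particular, it has regular singularities.

\sssec{The bifunctor}
Take $n=1$, $z_1=1$, and standardly filtered $X$ and $M$. Identify a truncation with modules over a finite free $R$-algebra $\Gamma$. Coinvariants are right exact in $N'$, so they equal $N'\otimes_\Gamma Z$ for a unique object $Z$. For standard $N'$, the preceding paragraph shows that $N'\otimes_\Gamma Z$ is free and that $\on{Tor}^\Gamma_{>0}(N',Z)=0$.

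Thus $Z$ is standardly filtered, with the multiplicities stated in (a), and is independent of the truncation once the latter is large. Set $X\otimes M=Z$, and extend to all objects by right exactness. Property (b) and the unit constraint express the fact that inserting the vacuum module does not change the coinvariants.

\sssec{The constraints}
Conjugating the universal block by $z^{L_0}$ gives a logarithmic intertwining operator $\CY(x,z)$, $x\in X$, from $M$ to $X\otimes M$. Its coefficients span $X\otimes M$. In particular, the two bifunctors agree on $\KL$.

For $f:X_1\otimes(X_2\otimes M)\to N$ and $g:(X_1\otimes X_2)\otimes M\to N$, the series
\begin{equation} \label{e:sewing}
f\circ\CY(x_1,z_1)\CY(x_2,z_2)\qquad\text{and}\qquad g\circ\CY(\CY(x_1,z_1-z_2)x_2,z_2)
\end{equation}
are formal horizontal families of blocks. By regularity they converge modulo every power of $\fm$.

Let $X_1,X_2,M$ be standardly filtered and $N$ costandardly filtered. We get maps from the two $\Hom$ modules to the module of horizontal sections over $z_1>z_2>0$. Both are injective modulo $\fm$, by the spanning property, and all three modules are free of the same rank. So both are bijective, and this defines the associator.

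The braiding is given by a clockwise half-turn, and $m_{X,M}$ is the clockwise monodromy of $\CY(x,z)$ around $0$. The pentagon, the hexagons and (c) follow from homotopies of paths in configuration spaces, as in \cite[Part II]{KL}. After inverting $\hbar$, the category $\KL_A$ is semisimple and \eqref{e:sewing} are the normalized solutions that define Drinfeld's associator. This gives (d).

\ssec{The generic level}

\sssec{} \label{sss:generic}
Replace $1+\hbar$ by a complex number $h$. For $h\notin\BQ$, Drinfeld's category is braided equivalent to the category of finite-dimensional representations of the quantum group, by an equivalence that preserves highest weights. This is the theorem of \cite{Dr} and \cite[Part III]{KL}; a proof in all types is given in \cite{NT}.

The structure constants of the two categories are meromorphic functions of $h$, and they generate a countable field $k_0$. Evaluation at a very general $h$ embeds $k_0$ into $\BC$, and expansion at $h=1$ embeds it into $\BC(\!(\hbar)\!)$. Let $L$ be a common extension of these two fields over $k_0$. We obtain an exact braided monoidal functor $\Phi$ from $\KL_A$ to representations of the quantum group over $L$. The module $\Phi(\Delta_\lambda)$ is irreducible with highest weight $\lambda$, and
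$$\Hom(M,N)\otimes_AL\simeq\Hom(\Phi M,\Phi N).$$
We write $f$ for $\Phi(f)$.

\section{Positivity for the KZ equation} \label{s:pos}

In this section we prove the non-vanishing statement on which Theorem \ref{t:A} rests.

\ssec{The statement}

\sssec{} \label{sss:Cartan}
Among the standard factors of $\Delta_{\lambda_1}\otimes\dots\otimes\Delta_{\lambda_n}$, the one with $\nu=\sum\lambda_i$ occurs once and has strictly largest $|\nu+\rho|$. Hence $\Hom(\Delta_\nu,\bigotimes\Delta_{\lambda_i})$ is free of rank one. Its generators are the injections with standardly filtered cokernel, and we call them \emph{Cartan maps}. Cartan maps can be composed to give Cartan maps.

The module $\Hom(\Delta_{\bar\mu}\otimes\Delta_\mu,\one)=\Hom(\Delta_\mu,\nabla_\mu)$ is also free of rank one. We call its generators \emph{contractions}.

\begin{thm} \label{t:pos}
Over $\BC$, let $\sft$ be a Cartan map, let $\sfs$ be a contraction, and let $\iota:\Delta_\lambda\to\nabla_\lambda$ be non-zero. Then the following composite is non-zero:
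$$\Delta_{\bar\mu}\otimes\Delta_{\mu+\lambda}\overset{1\otimes\sft}\longrightarrow\Delta_{\bar\mu}\otimes\Delta_\mu\otimes\Delta_\lambda\overset{\sfs\otimes\iota}\longrightarrow\nabla_\lambda.$$
\end{thm}

\begin{cor} \label{c:pos}
Over $A$, the composite of two Cartan maps with two nested contractions
$$\Delta_{\bar\lambda+\bar\mu}\otimes\Delta_{\mu+\lambda}\to\Delta_{\bar\lambda}\otimes\Delta_{\bar\mu}\otimes\Delta_\mu\otimes\Delta_\lambda\to\one$$
is a contraction.
\end{cor}

\begin{proof}
We must show that it is non-zero modulo $\hbar$. By Proposition \ref{p:fusion}(b), the map in the theorem corresponds to a non-zero map $\Delta_{\bar\lambda}\otimes\Delta_{\bar\mu}\to\nabla_{\bar\lambda+\bar\mu}$. This map is non-zero on the submodule $\Delta_{\bar\lambda+\bar\mu}$, since the other standard factors have no maps to $\nabla_{\bar\lambda+\bar\mu}$.
\end{proof}

\ssec{Proof of Theorem \ref{t:pos}}

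\sssec{}
The morphism $\sfs\otimes\iota$ is a horizontal family of blocks, with $\Delta_{\bar\mu},\Delta_\mu,\Delta_\lambda$ placed at $1,z,0$. Restrict it to the tops of the modules and identify $V^{\bar\mu}=(V^\mu)^*$. We get a function
$$P(z)\in\on{End}_\fg(V^\mu\otimes V^\lambda),\qquad 0<z<1.$$

Give $V^\mu$ and $V^\lambda$ inner products that are invariant under a compact form of $G$. Since $\kappa$ is positive definite, $\Omega=\sum_j x_j\otimes x_j$ with each $x_j$ acting by a Hermitian operator. Put $a_j=x_j\otimes1$. The operator $\Omega$ commutes with $P$, and \eqref{e:KZ} reads
\begin{equation} \label{e:P}
-P'=\frac1z\,\Omega P+\frac1{1-z}\sum_ja_jPa_j.
\end{equation}

\sssec{}
Put $C=\sum a_j^2=(\mu,\mu+2\rho)$. After rescaling $\sfs$, the second expansion in \eqref{e:sewing} gives
$$P(z)=(1-z)^C\bigl(\id+P_1\cdot(1-z)+P_2\cdot(1-z)^2+\cdots\bigr).$$
The eigenvalues of $Z\mapsto\sum a_jZa_j$ are at most $C$, because $CZ-\sum a_jZa_j=\frac12\sum[a_j,[a_j,Z]]$. So \eqref{e:P} determines the $P_n$ uniquely. The adjoint $P(z)^*$ is a solution of the same form. Hence $P(z)$ is Hermitian, and it is positive definite for $z$ close to $1$.

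Set $Q=z^{\Omega/2}Pz^{\Omega/2}$ and $b_j=z^{\Omega/2}a_jz^{-\Omega/2}$. Then
$$-Q'=\frac1{1-z}\sum_jb_jQb_j^*.$$
As long as $Q$ is positive definite, it increases when $z$ decreases. So it stays positive definite on $(0,1)$ and increases as $z\to0$. Let $v\in V^\mu\otimes V^\lambda$ be a vector of highest weight $\mu+\lambda$. We conclude that
\begin{equation} \label{e:bound}
z^{(\lambda,\mu)}\langle P(z)v,v\rangle=\langle Q(z)v,v\rangle
\end{equation}
is bounded away from zero as $z\to0$.

\sssec{}
The first expansion in \eqref{e:sewing} writes $P(z)$ near $0$ as a convergent sum of terms $z^a(\log z)^n$. These terms come from the generalized eigenspaces of $L_0$ on $\Delta_\mu\otimes\Delta_\lambda$. The smallest eigenvalue contributes the exponent $a=-(\lambda,\mu)$, and its generalized eigenspace is the top of $\sft(\Delta_{\mu+\lambda})$.

If the composite in the theorem were zero, only larger exponents would occur. Then \eqref{e:bound} would tend to zero, a contradiction. \qed

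\section{Proof of Theorem \ref{t:A}} \label{s:A}

We will prove the following deformed version. Theorem \ref{t:A} follows by restricting to the objects killed by $\hbar$.

\ssec{The statement over $A$}

\begin{thm} \label{t:A def}
There is an $A$-linear braided monoidal equivalence $\sF:\KL_A\simeq\sQ_A$ that preserves Weyl modules and their highest weights.
\end{thm}

The group $G$ has a finite cover that is the product of a torus and a simply connected semisimple group. Both categories for $G$ are cut out of those for the cover by the weight lattice. For a torus, both consist of $\cL$-graded $A$-modules with the braiding $q^{(\lambda,\mu)}$. So in this section we assume that $G$ is semisimple and simply connected, with fundamental weights $\omega_i$.

\begin{lem} \label{l:norm}
There are vectors $v_\lambda\in\Phi(\Delta_\lambda)$ and $w_\lambda\in\Phi(\Delta_{\bar\lambda})$, of weights $\lambda$ and $-\lambda$, such that the morphisms over $L$ defined by
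$$\sft:v_{\lambda+\mu}\mapsto v_\lambda\otimes v_\mu,\qquad\bar\sft:w_{\lambda+\mu}\mapsto w_\lambda\otimes w_\mu,\qquad\sfs:w_\lambda\otimes v_\lambda\mapsto1$$
are Cartan maps and contractions over $A$.
\end{lem}

\begin{proof}
Choose $v_{\omega_i}$ and $w_{\omega_i}$ so that some contraction pairs them to $1$. Write $\lambda$ as a sum of fundamental weights. Choose $v_\lambda$ so that some Cartan map sends it to the corresponding tensor product of the $v_{\omega_i}$, and choose $w_\lambda$ in the same way. By \eqref{e:braiding}, reordering the factors changes these vectors only by units of $A$. So $\sft$ and $\bar\sft$ are Cartan maps. The claim about $\sfs$ follows from Corollary \ref{c:pos} by induction.
\end{proof}

\ssec{The lattice}

\sssec{}
For $M\in\KL_A$, define $\sF(M)=\bigoplus_\lambda\sF(M)_\lambda\subset\Phi(M)$ by
\begin{equation} \label{e:F}
\sF(M)_\lambda=\bigcup_\mu\ \{f(w_\mu\otimes v_{\lambda+\mu})\mid f\in\Hom(\Delta_{\bar\mu}\otimes\Delta_{\lambda+\mu},M)\}.
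\end{equation}
Precomposition with $(1\otimes\sfs\otimes1)(\bar\sft\otimes\sft)$ shows that the union is increasing. Recall that $w_\mu\otimes v_{\lambda+\mu}$ generates $\Phi(\Delta_{\bar\mu}\otimes\Delta_{\lambda+\mu})$. For $\mu\gg0$, evaluation on this vector identifies maps to $\Phi(M)$ with $\Phi(M)_\lambda$; see \cite[Sect. 23.3]{Lu1}.

By a \emph{lattice} in an $L$-vector space we mean the $A$-span of a basis. For flat $M$, let $\sF^*(M)\subset\Phi(M)^*$ be the image of $\sF(DM)$ under the pairing $DM\otimes M\to\one$. Let $\sF'(M)\subset\Phi(M)$ consist of the vectors on which $\sF^*(M)$ takes values in $A$.

\begin{lem} \label{l:lattice}
\hfill

\noindent{\em(a)} We have $\sF(\one)=A$ and $\sF(M)\otimes\sF(N)\subset\sF(M\otimes N)$.

\smallskip
\noindent{\em(b)} For flat $M$, the union \eqref{e:F} stabilizes, and $\sF(M)\subset\sF'(M)$ are lattices.

\smallskip
\noindent{\em(c)} Let $0\to M_1\to M\to M_2\to0$ be an exact sequence of flat objects. Then $\sF(M_1)=\Phi(M_1)\cap\sF(M)$, and $\sF'(M)\to\sF'(M_2)$ is surjective.
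\end{lem}

\begin{proof}
(a) The first claim holds because $\sfs$ is a contraction. For the second, apply $\bar\sft\otimes\sft$ and braid the two middle factors. By \eqref{e:braiding}, this sends $w_{\mu+\mu'}\otimes v_{\nu+\nu'}$ to a unit times $w_\mu\otimes v_\nu\otimes w_{\mu'}\otimes v_{\nu'}$.

(b) For $\mu\gg0$ the terms of \eqref{e:F} are lattices, and the same holds for $DM$. By (a), the pairing of $\sF(DM)$ with $\sF(M)$ takes values in $A$. So $\sF(M)$ is contained in a lattice, and the union stabilizes because $A$ is Noetherian.

(c) If $f(w_\mu\otimes v_{\lambda+\mu})$ lies in $\Phi(M_1)$, then the composite of $f$ with $M\to M_2$ is zero. This proves the first claim. Applied to the dual sequence, it shows that $\sF^*(M_2)$ is a direct summand of $\sF^*(M)$, which gives the second.
\end{proof}

\ssec{Multiplicativity and exactness}

\begin{prop} \label{p:mult}
For standardly filtered $X$ and $Y$ we have $\sF^*(X\otimes Y)=\sF^*(X)\otimes\sF^*(Y)$.
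\end{prop}

\begin{proof}
The inclusion $\supset$ follows from Lemma \ref{l:lattice}(a) and the map $DY\otimes DX\to D(X\otimes Y)$.

For any flat $M$, the homogeneous elements of $\sF^*(M)$ are the functionals
$$\gamma_g:x\mapsto g(w_\mu\otimes v_\nu\otimes x),\qquad g:\Delta_{\bar\mu}\otimes\Delta_\nu\otimes M\to\one,$$
and for given $\mu,\nu$ the functional $\gamma_g$ determines $g$. Fix $\nu\gg0$, so that all homogeneous elements of $\sF^*(X\otimes Y)$ arise with this $\nu$.

List the weights $\xi_1,\xi_2,\dots$ of $\Phi(X)$ so that $|\nu+\xi_i+\rho|$ is non-increasing. Then $\xi_j>\xi_i$ implies $j<i$. The module $Z=\Delta_\nu\otimes X$ has a filtration with $Z_i/Z_{i-1}\simeq\Delta_{\nu+\xi_i}\otimes_AH_i$, where $H_i$ is free over $A$. The weight $\nu+\xi_i$ does not occur in $\Phi(Z/Z_i)$. So there is a linear map $p_i:\Phi(X)_{\xi_i}\to H_i\otimes_AL$ such that
$$v_\nu\otimes x\equiv v_{\nu+\xi_i}\otimes p_i(x)\pmod{\Phi(Z_{i-1})}.$$

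An element $\phi\in H_i^*$, together with $\sfs$, defines a map $Z_i\to\nabla_{\nu+\xi_i}$. This map extends to $Z$, and the associated functional is $\phi\circ p_i$. Therefore $\phi\circ p_i$ lies in $\sF^*(X)$, and it is non-zero if $\phi\neq0$. It follows that $p_i$ is surjective.

Now take $g:\Delta_{\bar\mu}\otimes Z\otimes Y\to\one$, and let $\gamma_i$ be the component of $\gamma_g$ on $\Phi(X)_{\xi_i}\otimes\Phi(Y)$. Let $i$ be the first index for which $g$ is non-zero on $\Delta_{\bar\mu}\otimes Z_i\otimes Y$. Then $\gamma_j=0$ for $j<i$, and $g$ induces a non-zero element of
$$H_i^*\otimes_A\Hom(\Delta_{\bar\mu}\otimes\Delta_{\nu+\xi_i}\otimes Y,\one)\subset H_i^*\otimes_A\sF^*(Y).$$
Its image under $p_i^*\otimes1$ is $\gamma_i$. So $\gamma_i$ is the first non-zero component of $\gamma_g$, and it lies in $\sF^*(X)\otimes\sF^*(Y)$. By the inclusion already proved, $\gamma_g-\gamma_i$ lies in $\sF^*(X\otimes Y)$. We conclude by induction on the number of non-zero components.
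\end{proof}

\begin{cor} \label{c:selfdual}
For every flat $M$ we have $\sF(M)=\sF'(M)$.
\end{cor}

\begin{proof}
Choose surjections $X\to DM$ and $Y\to M$ from standardly filtered objects. The resulting map $X\otimes Y\to\one$ is an element of $\sF^*(X\otimes Y)$. By the proposition, it sends $\sF'(X)\otimes\sF'(Y)$ into $A$. By Lemma \ref{l:lattice}(c), the pairing of $\sF'(DM)$ with $\sF'(M)$ then takes values in $A$. This says that $\sF'(DM)\subset\sF(DM)$. Now replace $M$ by $DM$.
\end{proof}

\sssec{} \label{sss:exact}
Thus $\sF$ is exact on flat objects and monoidal on standardly filtered ones, and $\sF(DM)$ is dual to $\sF(M)$. Every object has a two-term resolution by flat objects. We use such resolutions to redefine $\sF$ on non-flat objects. The result is an exact functor on $\KL_A$, which is monoidal because fusion is right exact.

This functor is faithful. Indeed, the simple object with highest weight $\lambda$ is the image of $\Delta_\lambda\to\nabla_\lambda/\hbar$. The vector $v_\lambda$ has non-zero image in $\sF(\nabla_\lambda)/\hbar$, since it pairs to $1$ with $w_\lambda\in\sF(\Delta_{\bar\lambda})$.

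\ssec{Divided powers}

The substitution $(E_i,F_i)\mapsto(a_iE_i,a_i^{-1}F_i)$ with $a_i\in L^\times$ preserves the relations, the coproduct and the braiding. So we may assume that $F_iv_{\omega_i}$ generates the rank one module $\sF(\Delta_{\omega_i})_{s_i\omega_i}$.

\begin{lem}
For flat $M$, the lattice $\sF(M)$ is stable under all $E_i^{(n)}$ and $F_i^{(n)}$.
\end{lem}

\begin{proof}
The element $\sfs(E_iw_{\omega_i}\otimes F_iv_{\omega_i})=-\sfs(K_iw_{\omega_i}\otimes v_{\omega_i})$ is a unit of $A$. Hence $E_iw_{\omega_i}\in\sF(\nabla_{\bar\omega_i})$.

The composition factors of $\nabla_{\bar\omega_i}/\Delta_{\bar\omega_i}$ are quotients of modules $\Delta_\nu$ with $|\nu+\rho|<|\bar\omega_i+\rho|$. For such $\nu$, the module $V^\nu$ has no weight in the $W$-orbit of $\bar\omega_i$. By exactness of $\sF$, we get $E_iw_{\omega_i}\in\sF(\Delta_{\bar\omega_i})$.

Embed $\Delta_\nu$ by a Cartan map into a tensor product of modules $\Delta_{\omega_j}$. The vector $F_i^{(n)}v_\nu$ goes to an $A$-linear combination of tensor products of the vectors $v_{\omega_j}$ and $F_iv_{\omega_i}$. So $F_i^{(n)}v_\nu\in\sF(\Delta_\nu)$, by Lemma \ref{l:lattice}(c). In the same way $E_i^{(n)}w_\mu\in\sF(\Delta_{\bar\mu})$. The lemma now follows from \eqref{e:F}, because
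$$E_i^{(n)}(w_\mu\otimes v_\nu)=E_i^{(n)}w_\mu\otimes v_\nu,\qquad F_i^{(n)}(w_\mu\otimes v_\nu)=w_\mu\otimes F_i^{(n)}v_\nu.$$
\end{proof}

\ssec{End of the proof}

\sssec{}
We have constructed an exact faithful braided monoidal functor $\sF:\KL_A\to\sQ_A$. It is full on flat objects. Indeed, $\Hom(M,N)\to\Hom(\sF M,\sF N)$ is a map between free modules of equal rank. It is injective modulo $\hbar$, by faithfulness applied to maps $M\to N/\hbar$.

\sssec{}
At any root of unity, the Steinberg module $\on{St}\in\sQ$ is simple, projective and injective \cite{Ne}. Being simple and projective, it is a Weyl module, say with highest weight $\sigma$. Comparing characters gives $\sF(\Delta_\sigma)/\hbar\simeq\on{St}$. Put $P_\lambda=\Delta_\sigma\otimes\Delta_\lambda$. The module $\sF(P_\lambda)$ is free over $A$ with projective reduction, so it is projective in $\sQ_A$.

These projectives generate $\sQ_A$. Indeed, let $E\in\sQ$ be simple. Then $\on{St}^*\otimes E$ is a non-zero injective module. A simple submodule of it is a composition factor of some $\sF(\Delta_\lambda)/\hbar$. This gives a non-zero map $\sF(\Delta_\lambda)\to\on{St}^*\otimes E$, and so a non-zero map $\sF(P_\lambda)\to E$.

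The map $\Hom(P_\lambda,N)\to\Hom(\sF P_\lambda,\sF N)$ is injective for every $N$. It is also surjective: write $N$ as a quotient of a flat object and use the projectivity of $\sF(P_\lambda)$. It follows that every object of $\KL_A$ has a presentation by sums of the $P_\lambda$, and that $\sF$ is an equivalence.

Finally, $\sF(\Delta_\lambda)$ has a simple head, in which $v_\lambda$ survives by Sect.~\ref{sss:exact}. So it is generated by $v_\lambda$, and it is the Weyl module. This proves Theorem \ref{t:A def}. \qed

\bigskip
\centerline{\bf Part II: The Iwahori case}

\section{From Kac--Moody modules to the mixed quantum group} \label{s:functor}

The group $G$ is again reductive. We identify $\KL_A$ with $\sQ_A$ by any equivalence as in Theorem \ref{t:A def}. We choose generators $v_\mu\in\Delta_\mu$ and $w_\mu\in\Delta_{\bar\mu}$ of weights $\mu$ and $-\mu$, and define $\sft$ by $v_{\lambda+\mu}\mapsto v_\lambda\otimes v_\mu$.

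In this section $R$ is $\BC$ or $S$. The letters $V,V'$ denote objects of $\sQ$ in the first case, and $A$-free objects of $\sQ_A$ in the second. They are rigid, so they act on $\sO_R$ by exact functors.

\ssec{Mixed modules}

\sssec{} \label{sss:mixed}
Let $\sB_R$ be the category of $\cL$-graded $R$-modules with a locally nilpotent action of $U^+$. Over $S$, a vector of degree $\lambda$ is assigned the weight $\lambda+y\rho$. The braiding $c_{V,P}:V\otimes P\to P\otimes V$ is defined and natural for all $P\in\sB_R$.

A \emph{mixed module} is an object $P\in\sB_R$ with isomorphisms $\sigma_Q:P\otimes Q\to Q\otimes P$ that are natural and multiplicative in $Q$, and that equal the flip times $q^{(|p|,\mu)}$ on $p\otimes k^\mu$. Here $Q$ runs over $\sB$ or $\sB_A$, respectively. Let $\sM_R$ be the category of mixed modules.

We recall the following from \cite[Sects. 4.4, 4.5, 5.3]{Ga}; it does not involve the order of $q$. The datum $\sigma$ amounts to a compatible action of the graded dual of $U^+$, which serves as the De Concini--Kac half. The forgetful functor $\sM_R\to\sB_R$ has an exact left adjoint $\ind$. The Verma module $\BM_q^\lambda=\ind(k^\lambda)$ is free of rank one over the dual of $U^+$. The category $\Rep_q^{\on{mxd}}(G)$ contains $D^b(\sM)$ as its bounded part and is compactly generated by the $\BM_q^\lambda$.

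\sssec{} \label{sss:Casimir}
The quantum Casimir operator \cite[Sect. 6.1]{Lu1} is built from a basis of $U^+$ and the dual basis, so it acts on $\BM_q^\lambda$ over $S$. This has the usual consequence. Let $\fp\subset S$ be a prime with residue field $k(\fp)$. If $\BM_q^\lambda\otimes_Sk(\fp)$ has a non-zero $U^+$-invariant vector of degree $\lambda-\gamma$, then
$$q^{2(\lambda+y\rho+\rho,\gamma)-(\gamma,\gamma)}-1\in\fp.$$

\ssec{Verma modules as a Drinfeld--Pl\"ucker family} \label{ss:I}

\sssec{}
Let $\sB^0$ be the full subcategory of $\sB$ (respectively, $\sB_A$) formed by finite direct sums of the modules $V\otimes k^\nu$ with $\nu$ dominant. It contains
$$Q^\lambda_\mu=\Delta_{\bar\mu}\otimes k^{\lambda+\mu}$$
whenever $\mu$ and $\lambda+\mu$ are dominant. The map $U^+\to Q_\mu^\lambda$, $u\mapsto uw_\mu\otimes1$, is surjective, and in any given degree it is bijective for $\mu\gg0$. The $Q_\mu^\lambda$ form an inverse system of quotients of $U^+$, and for every $P$ we have
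\begin{equation} \label{e:prorep}
P_\lambda=\underset{\mu}{\on{colim}}\,\Hom(Q_\mu^\lambda,P).
\end{equation}
In particular, every object of $\sB$ (respectively, $\sB_A$) is the colimit of the objects of $\sB^0$ that map to it.

\sssec{} \label{sss:morphisms}
By rigidity and the universal property of Weyl modules, a morphism $V\otimes k^\nu\to V'\otimes k^{\nu'}$ is zero unless $\mu=\nu-\nu'$ is dominant. In that case it has the form $v\otimes1\mapsto g(v\otimes v_\mu)\otimes1$ for a unique map $g:V\otimes\Delta_\mu\to V'$ of quantum group modules.

For dominant $\mu$ and $\nu$, the argument of Sect.~\ref{sss:Cartan} gives Cartan maps
$$\sft_{\mu,\nu}:\BM^{\mu+\nu}\to\Delta_\mu\otimes\BM^\nu,$$
unique up to a unit. Choose them arbitrarily for $\nu=0$, with $\sft_{0,0}=\id$. Normalize the others by $(1\otimes\sft_{\nu,0})\sft_{\mu,\nu}=(\sft\otimes1)\sft_{\mu+\nu,0}$. They are then associative. So we obtain a module functor
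$$\sI:\sB^0\to\sO_R,\qquad V\otimes k^\nu\mapsto V\otimes\BM^\nu,\qquad g\mapsto(g\otimes1)(1\otimes\sft_{\mu,\nu'}).$$

\sssec{} \label{sss:pi}
Let $R=\BC$. Composing $\sft_{\nu,0}$ with the projection $\BM^0\to\one$ gives a map $\BM^\nu\to\Delta_\nu$. It is surjective, because the head of $\Delta_\nu$ does not occur in the cokernel of $\sft_{\nu,0}$. We get surjections
$$\pi:\sI(V\otimes k^\nu)\to V\otimes\Delta_\nu.$$
They are natural on $\sB^0$, if the target is viewed as the value on $V\otimes k^\nu$ of the left adjoint to the restriction $\sQ\to\sB$.

\ssec{The functor} \label{ss:G}

\sssec{}
For $N\in\sO_R$, let $\sG(N)$ be the $R$-module generated by symbols $f[x]$, where $Q\in\sB^0$, $f:\sI(Q)\to N$ and $x\in Q$. The symbols are bilinear and satisfy $(f\circ\sI(g))[x]=f[g(x)]$. The grading and the action of $U^+$ on $x$ make $\sG(N)$ an object of $\sB_R$. By \eqref{e:prorep} and the Yoneda lemma,
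\begin{equation} \label{e:G}
\sG(N)_\lambda=\underset{\mu}{\on{colim}}\,\Hom(\sI(Q_\mu^\lambda),N)=\underset{\mu}{\on{colim}}\,\Hom(\Delta_{\bar\mu}\otimes\BM^{\lambda+\mu},N).
\end{equation}

The rule $v\otimes f[x]\mapsto(1\otimes f)[v\otimes x]$ makes $\sG$ a lax module functor, so $V\otimes\sG(N)\simeq\sG(V\otimes N)$. Put $P=\sG(N)$. The monodromy gives an automorphism $m_V=\sG(m_{V,N})$ of $V\otimes P$, and we define
$$\sigma_V=m_V\circ c_{V,P}^{-1}:P\otimes V\to V\otimes P.$$

\begin{prop} \label{p:mixed}
The maps $\sigma_V$ extend uniquely to a structure of mixed module on $\sG(N)$. This makes $\sG:\sO_R\to\sM_R$ a module functor.
\end{prop}

\begin{proof}
\emph{Step 1.} By Proposition \ref{p:fusion}(c) and the hexagon identity for $c$, the map $\sigma_{V'}$ for the object $V\otimes N$ is $(c_{V,V'}\otimes1)(1\otimes\sigma_{V'})$. This is the formula for the tensor product of the mixed modules $V$ and $P$. So the second assertion follows from the first.

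\smallskip
\emph{Step 2.} We claim that $\sigma_{V\otimes V'}=(1\otimes\sigma_{V'})(\sigma_V\otimes1)$. By the hexagon identity, this is equivalent to
\begin{equation} \label{e:m mult}
m_{V\otimes V'}=(1\otimes m_{V'})(1\otimes c_{V',P}^{-1})(m_V\otimes1)(1\otimes c_{V',P}).
\end{equation}
Since $\theta$ is a twist, we have
$$m_{V\otimes V',N}=(1\otimes m_{V',N})\,m_{V,V'\otimes N}\,(c_{V',V}c_{V,V'}\otimes1)^{-1}.$$
By Proposition \ref{p:fusion}(c), this gives
$$m_{V\otimes V'}=(1\otimes m_{V'})(c_{V',V}\otimes1)(1\otimes m_V)(c_{V',V}^{-1}\otimes1).$$
The last expression equals the right side of \eqref{e:m mult}, because $c_{V',V\otimes P}$ is natural with respect to the $U^+$-linear map $m_V$.

\smallskip
\emph{Step 3.} We claim that $\sigma_{\Delta_\mu}(p\otimes v_\mu)=q^{(|p|,\mu)}\,v_\mu\otimes p$. By naturality in $N$ and Step 1, we may assume that $N=\BM^\nu$ and $p=\id[1]$. Then $v_\mu\otimes p=\sft_{\mu,\nu}[1]$. The values of $\theta$ on $\BM^{\mu+\nu}$, $\Delta_\mu$ and $\BM^\nu$ show that $m_{\Delta_\mu}$ multiplies this vector by $q^{2(|p|,\mu)}$. Since $p$ is $U^+$-invariant, the claim follows from \eqref{e:braiding}.

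\smallskip
\emph{Step 4.} Embed $Q=V\otimes k^\mu$ into $V\otimes\Delta_\mu$. By Steps 2 and 3, $\sigma_{V\otimes\Delta_\mu}$ restricts to an isomorphism $\sigma_Q$. By Sect.~\ref{sss:morphisms}, every morphism in $\sB^0$ extends to the ambient quantum group modules. So $\sigma_Q$ is natural on $\sB^0$, and it extends uniquely to all $Q$ by taking colimits.

It suffices to check multiplicativity on pairs of objects of $\sB^0$. There it follows from Step 2, by restriction from the ambient modules. Step 3 gives the required value on $k^\mu$ for dominant $\mu$, and multiplicativity then gives it for all $\mu$.
\end{proof}

\section{Fusion and Wakimoto modules} \label{s:Wak}

In this section we work over $\BC$. We show that the functors $J_\nu$ commute with fusion, and use this to control the colimit \eqref{e:G}.

\ssec{Convolution commutes with fusion}

\sssec{} \label{sss:Wak}
We need the following facts about Wakimoto modules at a negative rational level. They are due to \cite{Fr,FG}; see \cite[Sects. 2.5, 3.4, 3.6]{Ga} for the present conventions.
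\begin{itemize}
\item The module $\BW^\lambda\in\sO$ has the same composition factors as $\BM^\lambda$. In particular, the $\BW^\lambda$ generate $D^b(\sO)$.
\item We have $\BW^\lambda\simeq\BM^\lambda$ if $\lambda$ is dominant, and $\BW^\lambda\simeq\BM^{\vee,\lambda}$ if $-\lambda-2\rho$ is dominant.
\item The $J_\nu$, $\nu\in\Lambda^\sharp$, are autoequivalences of $D^b(\sO)$, with $J_\nu J_{\nu'}\simeq J_{\nu+\nu'}$ and $J_\nu\BW^\lambda\simeq\BW^{\lambda+\nu}$.
\end{itemize}

The next statement is an affine version of the fact that twisting functors commute with tensoring by finite-dimensional modules \cite{AS}. For twists by automorphisms, compare \cite{Li}.

\begin{prop} \label{p:J}
The functor $J_\nu$ is a $\KL$-module endofunctor of $D^b(\sO)$, and it carries $m_{X,N}$ to $m_{X,J_\nu N}$.
\end{prop}

\begin{proof}
The functor $J_\nu$ is a composite of equivalences $j_{w,*}\star-:D^b(\sO^\xi)\to D^b(\sO^{w\xi})$ and their inverses. Here $w$ is a simple reflection or an element of length zero in the extended affine Weyl group. So it suffices to treat $j_{w,*}$.

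Choose a representative $g\in G(\BC[t^{\pm1}])$ of $w$. If $w$ has length zero, the functor is the twist $T(N)={}^gN$. If $w$ is a simple reflection, the functor is this twist followed by averaging along one root subgroup. Explicitly, it is $N\mapsto{}^g\on{Cone}(N\to N[f^{-1}])$, where $f$ is the corresponding negative simple root vector. In other words, it is the left derived functor of Arkhipov's functor $T(N)={}^g(N[f^{-1}]/N)$. Standardly filtered modules are acyclic for $T$.

Let $f_z\in\fg(\CO)$ and $g_z\in G(\CO)$ be the Taylor expansions at $z\in\BC^\times$. They act on any $X\in\KL$, the former locally nilpotently, and they commute with $\partial_z+L_{-1}$. An intertwining operator $\CY$ from $M$ to $N$ satisfies $[f,\CY(x,z)]=\CY(f_zx,z)$. Extend it to the localizations by the finite sum
$$\CY(x,z)f^{-n}u=\sum_{j\geq0}\binom{n+j-1}{j}f^{-n-j}\,\CY(f_z^jx,z)u,\qquad u\in M,\ n\geq 1.$$
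Then pass to the quotients and replace $x$ by $g_z^{-1}x$. (In the length zero case only the last step is needed.)

For each $z$, this procedure localizes and twists a map of $\fg_{\on{out}}$-modules, so it produces a block. These blocks are horizontal in $z$, by the commutation with $\partial_z+L_{-1}$. We get an intertwining operator from $TM$ to $TN$, and hence a natural map $X\otimes TM\to T(X\otimes M)$.

The two series in \eqref{e:sewing} are transformed by one and the same finite formula. It is the formula above, with $f_{z_1}\otimes1+1\otimes f_{z_2}$ in place of $f_z$ and $g_{z_1}\otimes g_{z_2}$ in place of $g_z$. So our map is compatible with the associators. Thus $T$ is a lax module functor, and by Theorem \ref{t:A} it is a module functor. It preserves the monodromy, since $f_z$ and $g_z$ are single-valued in $z$.

These structures pass to the derived functor, because fusion preserves standardly filtered modules.
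\end{proof}

\ssec{Consequences for the functor $\sI$}

\begin{cor} \label{c:J}
\hfill

\noindent{\em(a)} For dominant $\nu\in\Lambda^\sharp$ there is an isomorphism of module functors $J_\nu\sI(Q)\simeq\sI(Q\otimes k^\nu)$.

\smallskip
\noindent{\em(b)} The module $\sI(Q_\mu^\lambda)$ is filtered by one copy of $\BW^\lambda$ and by modules $\BW^{\lambda'}$ with $\lambda'>\lambda$.

\smallskip
\noindent{\em(c)} The transition maps $\sI(Q_{\mu'}^\lambda)\to\sI(Q_\mu^\lambda)$ are surjective.
\end{cor}

\begin{proof}
(a) Fix an isomorphism $J_\nu\BM^0\simeq\BM^\nu$. Then $J_\nu(\sft_{\mu,0})$ is a non-zero map to $\Delta_\mu\otimes\BM^\nu$ from a module isomorphic to $\BM^{\mu+\nu}$. There is a unique isomorphism $J_\nu\BM^\mu\simeq\BM^{\mu+\nu}$ that turns it into $\sft_{\mu,\nu}$. Cartan maps are associative and injective, so these isomorphisms turn every $J_\nu(\sft_{\mu,\mu'})$ into $\sft_{\mu,\mu'+\nu}$.

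(b) Take $\nu\gg0$ in $\Lambda^\sharp$. The module $\sI(Q_\mu^{\lambda+\nu})$ is filtered by Verma modules with dominant highest weights, namely the weights of $Q_\mu^{\lambda+\nu}$. Apply $J_\nu^{-1}$.

(c) Again take $\nu\gg0$ in $\Lambda^\sharp$, and let $\tau:\sI(Q_{\mu'}^{\lambda+\nu})\to\sI(Q_\mu^{\lambda+\nu})$ be the transition map. The composite $\pi\circ\tau$ is surjective, because the left adjoint in Sect.~\ref{sss:pi} preserves surjections.

For $\nu\gg0$, the source and the target of $\pi:\Delta_{\bar\mu}\otimes\BM^{\lambda+\nu+\mu}\to\Delta_{\bar\mu}\otimes\Delta_{\lambda+\nu+\mu}$ have the same standard multiplicities. Since $\nabla_\xi\subset\BM^{\vee,\xi}$, a dimension count shows that every map from the source to a dual Verma module factors through $\pi$. So the cokernel of $\tau$ has no non-zero maps to dual Verma modules, and it vanishes.

The kernel of $\tau$ is then filtered by Verma modules with dominant highest weights. Hence $J_\nu^{-1}(\ker\tau)$ lies in the heart $\sO$, and $J_\nu^{-1}(\tau)$ is surjective.
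\end{proof}

\section{Proof of Theorem \ref{t:B}} \label{s:B}

We first compute $\sG$ on dual Verma modules. We then pass to the derived functor, establish (ii) and (iii), deduce that it is an equivalence, and finally check (i).

\ssec{Dual Verma modules}

\sssec{} \label{sss:stab}
Let $R=\BC$ or $S$, and take $N=\BM^{\vee,\xi}$ in \eqref{e:G}. For $\mu\gg0$ the terms are free, of the same rank as $U^+_{\xi-\lambda}$. The transition maps are injective modulo $\fm$, by Corollary \ref{c:J}(c). So the colimit stabilizes.

Thus $\sG(\BM^{\vee,\xi})$ is free over $R$, has the character of $\BM_q^\xi$, and commutes with reduction modulo $\fm$. A generator of its top component defines a map
$$u_\xi:\BM_q^\xi\to\sG(\BM^{\vee,\xi}).$$

\begin{prop} \label{p:antidom}
If $\lambda+\rho$ is antidominant, then $u_\lambda$ is an isomorphism.
\end{prop}

\begin{proof}
We work over $S$ and fix a degree $\lambda-\beta$. In this degree $u_\lambda$ is a square matrix. By Krull's principal ideal theorem, it suffices to show that it is injective over $k(\fp)$ for every prime $\fp\neq\fm$.

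\smallskip
\emph{Step 1.} Let $\nu=2n\rho$ with $n\geq 0$. By rigidity,
$$\RHom(\BM^\xi,\nabla_\nu\otimes\BM^{\vee,\lambda-\nu})\simeq\RHom(\Delta_{\bar\nu}\otimes\BM^\xi,\BM^{\vee,\lambda-\nu}).$$
So $\nabla_\nu\otimes\BM^{\vee,\lambda-\nu}$ is costandardly filtered. Its factors are one copy of $\BM^{\vee,\lambda}$ and modules $\BM^{\vee,\lambda-\gamma}$ with $\gamma>0$. Antidominance gives $|\lambda+\rho-\gamma|>|\lambda+\rho|$, so $\BM^{\vee,\lambda}$ is a submodule. After applying $\sG$, its inclusion is an isomorphism in degree $\lambda$. Therefore the composite
$$\BM_q^\lambda\to\nabla_\nu\otimes\BM_q^{\lambda-\nu}\overset{1\otimes u_{\lambda-\nu}}\longrightarrow\nabla_\nu\otimes\sG(\BM^{\vee,\lambda-\nu})$$
factors through $u_\lambda$. Here the first arrow matches the top components.

The first arrow stays injective after any base change, since its projection to $v_\nu\otimes\BM_q^{\lambda-\nu}$ is bijective. It remains to find $n$ such that $u_{\lambda-\nu}\otimes k(\fp)$ is injective in the degrees $\lambda-\nu-\gamma$ with $0\leq\gamma\leq\beta$.

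\smallskip
\emph{Step 2.} If this fails for a given $n$, the kernel contains a non-zero $U^+$-invariant vector of degree $\lambda-\nu-\gamma$, for some $0<\gamma\leq\beta$. Put
$$a=(\lambda-2n\rho+\rho,\gamma)-\tfrac12(\gamma,\gamma).$$
By Sect.~\ref{sss:Casimir}, we have $\exp\bigl(2\pi i(1+\hbar)(a+y(\rho,\gamma))\bigr)-1\in\fp$. This forces $a\in\BZ$ and
$$a\hbar+(1+\hbar)(\rho,\gamma)\,y\in\fp.$$
For fixed $\gamma$, two such elements with different $n$ generate $\fm$. So each of the finitely many $\gamma$ excludes at most one value of $n$.
\end{proof}

\ssec{The derived functor and properties (ii), (iii)}

\sssec{}
From now on $R=\BC$. By \eqref{e:G}, the functor $\sG$ is left exact, and it is exact on costandardly filtered modules. Every object of $\sO$ has a finite right resolution by such modules. So we have the DG functor
$$\sF^I:=R\sG:D^b(\sO)\to D^b(\sM).$$

The construction of Sect.~\ref{ss:G} also makes sense for $N\in D^b(\sO)$, with $f$ ranging over morphisms in the derived category. By \eqref{e:G}, it gives a cohomological functor to $\sM$. This functor kills $N[i]$ for $i\neq0$ and costandardly filtered $N$. Hence it is $H^0\circ\sF^I$.

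\sssec{}
Let $\nu\in\Lambda^\sharp$ be dominant. By Corollary \ref{c:J}(a), the rule $f[x]\otimes1\mapsto(J_\nu f)[x\otimes1]$ defines a map of module functors
$$H^0(\sF^IN)\otimes k^\nu\to H^0(\sF^IJ_\nu N).$$
It is bijective by \eqref{e:G}, since $Q_\mu^\lambda\otimes k^\nu=Q_\mu^{\lambda+\nu}$. It respects the maps $m_V$, by Proposition \ref{p:J} and because $k^\nu$ has trivial double braiding with every $V$. So it is an isomorphism of mixed modules.

In particular, $\sF^I(-)\otimes k^\nu$ and $\sF^I\circ J_\nu$ both send tilting modules to the heart, and they are naturally isomorphic on tilting modules. The DG category $D^b(\sO)$ is that of bounded complexes of tilting modules. So the two DG functors are isomorphic. Dominant elements generate $\Lambda^\sharp$, and (ii) follows.

\sssec{}
Given $\lambda$, take $\nu\gg0$ in $\Lambda^\sharp$. By Sect.~\ref{sss:Wak}, property (ii) and Proposition \ref{p:antidom},
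$$\sF^I(\BW^\lambda)\simeq\sF^I(J_\nu\BM^{\vee,\lambda-\nu})\simeq\BM_q^{\lambda-\nu}\otimes k^\nu\simeq\BM_q^\lambda.$$
This is (iii).

\ssec{The functor is an equivalence}

\sssec{}
For $Q\in\sB^0$, the map $x\mapsto\id[x]$ induces an isomorphism
\begin{equation} \label{e:ind}
\ind(Q)\simeq\sF^I(\sI(Q)).
\end{equation}
Indeed, both sides are module functors, so we may assume that $Q=k^\nu=Q^\nu_0$. The right side is then $\BM_q^\nu$, by (iii). The vector $\id[1]$ has degree $\nu$, and it is non-zero by Corollary \ref{c:J}(c).

\sssec{}
Fix $N=\BM^{\vee,\xi}$. Call $M\in D^b(\sO)$ \emph{good} if the map $\RHom(M,N)\to\RHom(\sF^IM,\sF^IN)$ is an isomorphism.

We claim that $\sI(Q^\lambda_\mu)$ is good for $\mu\gg0$. The source of the map is $\sG(N)_\lambda$, placed in degree $0$, by Sect.~\ref{sss:stab}. By \eqref{e:ind}, the target is $\RHom_\sB(Q_\mu^\lambda,\sG(N))$. The module $\sG(N)$ has a resolution by cofree objects of $\sB$ whose weights are $\leq\xi$. On all modules with weights $\leq\xi$, the functor $\Hom(Q_\mu^\lambda,-)$ is the $\lambda$-component once $\mu\gg0$. So the target is also $\sG(N)_\lambda$. Both identifications send $f$ to $f[w_\mu\otimes1]$, which proves the claim.

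\sssec{}
Fix a regular dominant $\nu_0\in\Lambda^\sharp$. We show that every $\BW^\lambda$ is good, by descending induction on the integer $(\lambda,\nu_0)$.

If $(\lambda,\nu_0)>(\lambda',\nu_0)$, then for $n\gg0$ we have
$$\RHom(\BW^\lambda,\BW^{\lambda'})\simeq\RHom(\BM^{\lambda+n\nu_0},\BM^{\lambda'+n\nu_0})=0,$$
because $|\lambda+n\nu_0+\rho|>|\lambda'+n\nu_0+\rho|$. The object $N$ is built from finitely many Wakimoto modules, so $\RHom(\BW^\lambda,N)=0$ when $(\lambda,\nu_0)$ is large. Also $\RHom(\BM_q^\lambda,\sG(N))=0$ unless $\lambda\leq\xi$. This starts the induction. The induction step follows from the claim above and Corollary \ref{c:J}(b).

The Wakimoto modules generate $D^b(\sO)$, and so do the dual Verma modules. Hence $\sF^I$ is fully faithful. By (iii), its image is generated by the $\BM_q^\lambda$. Its ind-extension is therefore an equivalence $\gmod^I_{-\kappa}\simeq\Rep_q^{\on{mxd}}(G)$.

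\ssec{Property (i)}

For dominant $\nu$, the left adjoint $\on{Av}_!$ of the forgetful functor $D^b(\KL)\to D^b(\sO)$ sends $\BM^\nu$ to $\Delta_\nu$; see \cite[Sect. 9.2]{Ga}. Together with rigidity, this shows that for $X\in\KL$ the map $\pi$ induces
$$\Ext^i_\KL(V\otimes\Delta_\nu,X)\simeq\Ext^i_\sO(V\otimes\BM^\nu,X).$$

For $i=0$ we get $\Hom(\sI(Q),X)=\Hom_\sB(Q,X)$, and so $\sG(X)\simeq X$ by \eqref{e:prorep}. This is an isomorphism of module functors. It therefore identifies $m_V$ with $m_{V,X}=c_{X,V}c_{V,X}$, and $\sigma_V$ with $c_{X,V}$. Thus $\sG(X)$ is the restriction of $X$ to the mixed quantum group.

Now let $X$ be tilting in $\KL$, and take $i>0$ and $V=\Delta_{\bar\mu}$. We see from \eqref{e:G} that $\sF^I(X)$ has no higher cohomology. So the two functors in (i) take tilting modules to the heart and agree on them. Hence they agree on $D^b(\KL)$, and on its ind-completion. This completes the proof of Theorem \ref{t:B}. \qed

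\ssec{Two consequences for the spherical equivalence}

Part (a) below extends the theorem on derived Weyl modules of \cite[Sect. 9.2]{Ga} to all negative rational levels. Part (b) is the negative level half of the conjecture in \cite[Sect. 12.1]{Ga}, whose notation we use.

\begin{cor}
Let $\lambda\in\cL$.

\smallskip
\noindent{\em(a)} The object $\sF(\on{Av}_!\BW^\lambda)$ is the derived quantum Weyl module with highest weight $\lambda$.

\smallskip
\noindent{\em(b)} Assume that $q$ satisfies the standing assumption of \cite[Sect. 5.2]{Ga}. Then $\sF$ intertwines the functors $\on{C}^{\frac\infty2}(\mathfrak n^-(\mathcal K),-)^\lambda$ and $\on{C}^\cdot(U_q^{\on{DK}}(N^-),-)^\lambda$.
\end{cor}

\begin{proof}
For (a), pass to left adjoints in (i) and apply (iii).

For (b), it suffices by (i) to prove the same statement for $\sF^I$. Both functors are continuous. By \cite[Sect. 12.1]{Ga}, they take the value $\BC[-\dim N]$ on $\BW^{\lambda-2\rho}$ and $\BM_q^{\lambda-2\rho}$, respectively, and they vanish on the other generators. The complex $\RHom(\BM_q^\mu,\BM_q^{\mu'})$ vanishes unless $\mu\leq\mu'$, and it equals $\BC$ for $\mu=\mu'$. A module over such a directed DG category that is supported at a single object is determined by its value there.
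\end{proof}

\end{document}
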